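# Complemented subspaces of $L_p$ that are not Banach lattices

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $1<p<\infty$, $p\ne2$, we construct a complemented subspace of $L_p[0,1]$ that is not isomorphic to any Banach lattice. In particular, there is a separable $\mathcal L_p$-space without an unconditional basis. One orthogonal projection works for all $p$, and the construction gives continuum many non-isomorphic examples. We also find uniformly complemented finite-dimensional subspaces of $L_p$ whose unconditional basis constants tend to infinity.

## 1. Introduction

Is every complemented subspace of a Banach lattice isomorphic to a Banach lattice? Casazza, Kalton and Tzafriri [CKT] called this one of the most important problems of the theory. Jardón-Sánchez, Laustsen, Taylor, Tradacete and Troitsky [JLTTT, Proposition 4.2 and Remark 4.3] reduced it to a question about free Banach lattices and extended it to lattices with convexity conditions. A classical case, going back to the beginnings of $\mathcal L_p$-theory, is the following (see [AO] for background).

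> Does every complemented subspace of $L_p=L_p[0,1]$, $1<p<\infty$, have an unconditional basis, or at least a lattice structure?

### Previous results

A complemented subspace of $L_p$ is isomorphic to a Hilbert space or is an $\mathcal L_p$-space [LR], and it has a Schauder basis [JRZ]. After work of Rosenthal [R] and Schechtman [S], Bourgain, Rosenthal and Schechtman [BRS] constructed $\aleph_1$ non-isomorphic complemented subspaces of $L_p$ for $p\neq 2$. All these examples have unconditional bases. See [KMS] for recent extensions.

The general lattice problem was answered negatively by de Hevia, Martínez-Cervantes, Salguero-Alarcón and Tradacete [HMST], using a space of Plebanek and Salguero-Alarcón [PS]. That space is neither separable nor reflexive. The 2025 survey [HT] lists the separable problem as open. It also lists as open the conjecture of Figiel, Johnson and Tzafriri [FJT] that complemented subspaces of lattices have *DPR local unconditional structure*. This means that every finite-dimensional subspace lies in a finite-dimensional subspace with uniformly bounded unconditional basis constant.

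I also recall a 2026 announcement by A. Acuaviva of a complemented subspace of a sum $(\bigoplus\ell_{p_j}^{N_j})_2$, with varying exponents, that has no unconditional basis and fails the DPR property. I have not been able to consult it, and nothing here depends on it. I claim no priority for counterexamples in unspecified separable lattices. Failure of the DPR property cannot settle the $L_p$ problem, since every complemented subspace of $L_p$ has that property.

### New results

**Theorem A.** *Over either scalar field, for every infinite $\Lambda\subset\mathbb N$ there is an orthogonal projection $P_\Lambda$ on $L_2$, bounded on $L_p$ for all $1<p<\infty$, with the following properties for every such $p\neq2$.*

1. *$P_\Lambda(L_p)$ is not isomorphic to any Banach lattice. In particular, it is a separable $\mathcal L_p$-space without an unconditional basis.*
2. *$P_\Lambda(L_p)$ is isomorphic to a complemented subspace of $P_{\Lambda'}(L_p)$ if and only if $\Lambda\setminus\Lambda'$ is finite.*

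Thus $L_p$ has continuum many non-isomorphic complemented subspaces. Since $L_p$ is $p$-convex, the question of [JLTTT] has a negative answer among separable, uniformly convex, $s$-convex lattices for every $s<\infty$. Since the Haar basis is unconditional, $L_p$ itself shows that unconditional bases do not pass to complemented subspaces.

The finite-dimensional problem also has a negative answer.

**Theorem B.** *For $1<p<\infty$, $p\ne2$, there are uniformly complemented finite-dimensional subspaces of $L_p$ whose unconditional basis constants tend to infinity.*

A counterexample to the conjecture of [FJT] is a by-product (Corollary 7).

### Method

We take $M$ mutually unbiased bases of a finite-dimensional Hilbert space. Section 2 gives a complemented embedding into $L_p$ under which every vector of every one of these bases has small support, with constants independent of $M$. A lattice structure would have to supply a large coordinate for each of these vectors, and a dimension count rules this out. In an infinite direct sum, the other summands might supply the missing coordinates. We prevent that with a matrix norm whose summands are mutually incomparable (Sections 3 and 4).

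The bases are the standard quadratic-phase bases; see [WF]. The matrix norm builds on [R], [S] and the partition norms of [AT]. The idea of making several bases sparse at once was suggested by the two families of "dictators" on spaces of linear maps in [EKL].

### Conventions

Unless stated otherwise,
$$2<p<\infty,\qquad r=p/2,\qquad \theta=1/2-1/p .$$
Hilbert norms are written $|\cdot|$, and $\varepsilon=(\varepsilon_a)$ denotes independent random signs. In Sections 2 and 3, constants implicit in $\lesssim$ depend only on $p$.

We use the Khintchine–Kahane inequalities and Rosenthal's inequality [R, Lemma 1]: for independent $X_a\ge0$,
$$\mathbb E\Big(\sum X_a\Big)^r\lesssim\Big(\sum\mathbb EX_a\Big)^r+\sum\mathbb EX_a^r. \tag{1}$$
A random variable is *$\delta$-sparse* if it equals $1/\delta$ with probability $\delta$ and is $0$ otherwise.

## 2. Making many bases sparse at once

Fix an integer $M\ge2$ and a prime $q\ge2^{M^2}$. Let $G=\mathbb F_q^{2M+2}$, $N=|G|$, and let $H$ be the complex space $\ell_2(G)$. Put
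$$K=M^\theta,\qquad \kappa=\lfloor q^{1/4}\rfloor,\qquad \eta=M^{1/2}\kappa^{-\theta}.$$
Then $K^p=M^{r-1}$. For fixed $p$, we have $K\eta\to0$ and $\kappa/K^2\to\infty$ as $M\to\infty$.

Let $\chi$ be a nontrivial additive character of $\mathbb F_q$, and define
$$v_{t,a}(z)=N^{-1/2}\chi(t\,z\cdot z+a\cdot z)\qquad(1\le t\le M,\ a\in G).$$
For each $t$ these vectors form an orthonormal basis. By the modulus of the quadratic Gauss sum, $|\langle v_{t,a},v_{s,b}\rangle|=N^{-1/2}$ for $s\ne t$. Let $V$ be the set of all $MN$ vectors.

Let $\mathcal H=\ell_2(\mathbb N^2;H)$, viewed as a space of matrices. Write $x^{kl}$ for the matrix whose only nonzero entry is $x\in H$, in cell $(k,l)$. Put
$$\mathcal V=\{v^{kl}:v\in V,\ k,l\in\mathbb N\},\qquad \rho(y)=\Big(\sum_{v\in\mathcal V}|\langle y,v\rangle|^p\Big)^{1/p}.$$
Note that $\sum_{v\in\mathcal V}|\langle y,v\rangle|^2=M|y|^2$. We identify $H$ with one cell when convenient.

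**Lemma 1.**

(a) *If $S\subset\mathcal V$ has at most $\kappa$ elements in each cell, then $\sum_{v\in S}|\langle y,v\rangle|^2\le2|y|^2$.*

(b) *If $s_v\ge0$, $\sum s_v\le Mb^2$, and $S$ indexes the $\kappa$ largest terms, then $\sum_{v\notin S}s_v^r\le(\eta b)^p$.*

(c) *$\rho(y)\le(\sqrt2+\eta)|y|\lesssim|y|$.*

*Proof.* In (a), the Gram matrix has absolute row sums at most $1+\kappa N^{-1/2}\le2$. In (b), use $s_v\le Mb^2/\kappa$ for $v\notin S$. Together they give (c). ∎

**Proposition 2.** *There is a random positive semidefinite operator $W$ on $H$, taking finitely many values and not depending on $p$, such that*

(i) *$\mathbb EW=I$;*

(ii) *$\mathbb P(Wv\ne0)\le1/M$ for every $v\in V$;*

(iii) *$\mathbb E\langle Wx,x\rangle^r\lesssim|x|^p+K^p\rho(x)^p$ for every $x\in H$.*

*Proof.* **Construction.** For $u\in G$, define a unitary $U_t(u)$ by $U_t(u)v_{t,a}=\chi(a\cdot u)v_{t,a}$. Explicitly,
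$$(U_t(u)x)(z)=\chi(-2t\,u\cdot z-t\,u\cdot u)\,x(z+u).$$
Hence $U_s(u)$ and $U_t(w)$ commute whenever $u\cdot w=0$. For $s\ne t$ and $|x|=1$, Parseval's identity on $G\times G$ gives
$$\sum_{u,w}|\langle U_s(u)U_t(w)x,x\rangle|^2
=N^2\sum_{a,b}|\langle x,v_{t,b}\rangle\langle v_{t,b},v_{s,a}\rangle\langle v_{s,a},x\rangle|^2=N. \tag{2}$$

Choose $u_1,\dots,u_M$ successively, with $u_t$ uniform on $\{u:u\cdot u_s=0\text{ for all }s<t\}$. Given its predecessors, $u_t$ takes each value with probability at most $q^{-M-2}$. Therefore
$$\mathbb P(u_s=u,\ u_t=w)\le q^{-2}N^{-1}\qquad(s\ne t). \tag{3}$$
We also have
$$\mathbb P(b\cdot u_t=0)\le2/q\qquad(b\in G\setminus\{0\}). \tag{4}$$
Indeed, if $b\notin\operatorname{span}(u_1,\dots,u_{t-1})$, the conditional probability is $1/q$. Otherwise $u_s\in\operatorname{span}(b,u_1,\dots,u_{s-1})$ for some $s<t$. That event has probability at most $Mq^Mq^{-M-2}\le1/q$.

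For $c\in\mathbb F_q$, let
$$Q_{t,c}=q^{-1}\sum_{\lambda\in\mathbb F_q}\chi(-\lambda c)U_t(\lambda u_t).$$
This is the orthogonal projection onto $\operatorname{span}\{v_{t,a}:a\cdot u_t=c\}$. All the $Q_{t,c}$ commute. Take independent $M^{-1}$-sparse variables $\xi_{t,c}$, independent of $\mathbf u=(u_t)$, and set
$$W_t=\sum_c\xi_{t,c}Q_{t,c},\qquad W=W_1\cdots W_M.$$
Given $\mathbf u$, the $W_t$ are independent commuting positive operators with mean $I$. This proves positivity and (i). For $v=v_{t,a}$ we have $W_tv=\xi_vv$, where $\xi_v:=\xi_{t,a\cdot u_t}$. This proves (ii).

**Proof of (iii).** Let $|x|=1$ and expand
$$\langle Wx,x\rangle=\sum_{A\subset\{1,\dots,M\}}Z_A,\qquad Z_A=\Big\langle\prod_{t\in A}(W_t-I)x,x\Big\rangle .$$
Call a random variable $Z$ *negligible* if $|Z|\le(2M)^M$ and $\mathbb E|Z|\le2(2M)^Mq^{-1/8}$. In that case
$$\|Z\|_r\le2(2M)^Mq^{-1/(8r)}\lesssim1,$$
because $q\ge2^{M^2}$.

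Suppose $A$ contains distinct elements $s,t$. Then
$$Z_A=\sum_{c\in\mathbb F_q^A}\mu(c)\prod_{h\in A}(\xi_{h,c_h}-1),\qquad \mu(c)=\Big\langle\prod_{h\in A}Q_{h,c_h}x,x\Big\rangle.$$
Here $\mu$ is a probability vector depending only on $\mathbf u$. The products of the centred variables are orthogonal and have second moments at most $M^M$. Passing to the $(s,t)$-marginal can only increase $\sum\mu(c)^2$. Applying Parseval to that marginal gives
$$\mathbb EZ_A^2\le M^Mq^{-2}\sum_{\lambda,\lambda'\in\mathbb F_q}\mathbb E|\langle U_s(\lambda u_s)U_t(\lambda'u_t)x,x\rangle|^2\le3M^M/q.$$
For the last step, there are at most $2q$ terms with $\lambda\lambda'=0$, each at most $1$. Every other term is at most $q^{-2}$, by (2) and (3). Since $|Z_A|\le M^M$, the sum $\sum_{|A|\ge2}Z_A$ is negligible.

The terms with $|A|=1$ add up to $\sum_{v\in V}(\xi_v-1)s_v$, where $s_v=|\langle x,v\rangle|^2$. Let $S$ index the $\kappa$ largest $s_v$. Say that distinct vectors $v_{t,a},v_{t,b}$ *collide* if $a\cdot u_t=b\cdot u_t$. By (4), a given pair collides with probability at most $2/q$. Thus $Z'=\sum_{v\notin S}(\xi_v-1)s_v$ satisfies
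$$|Z'|\le M^2,\qquad \mathbb E(Z')^2\le M\big(M^2/\kappa+2M^2/q\big)\le4M^3q^{-1/4}.$$
So $Z'$ is negligible.

Finally, let $X=\sum_{v\in S}\xi_vs_v$. Lemma 1(a) gives $\sum_{v\in S}s_v\le2$, so $X\le2M$. The event $B$ that two members of $S$ collide depends only on $\mathbf u$ and has probability at most $q^{-1/2}$. Hence $X1_B$ is negligible. Given $\mathbf u$ outside $B$, the variables $(\xi_v)_{v\in S}$ are independent, and (1) gives
$$\mathbb EX^r1_{B^c}\lesssim1+M^{r-1}\rho(x)^p.$$
Now (iii) follows from $0\le\langle Wx,x\rangle\le1+X+|Z'|+|\sum_{|A|\ge2}Z_A|$. ∎

## 3. The spaces and the projections

For $y\in\mathcal H$, define
$$\operatorname{row}(y)^p=\sum_k|y(k,\cdot)|^p,\quad \operatorname{col}(y)^p=\sum_l|y(\cdot,l)|^p,\quad \operatorname{cell}(y)^p=\sum_{k,l}|y(k,l)|^p.$$
Each of these three norms is at most $|y|$. Let $Y(M)$ be $\mathcal H$ with the norm
$$\|y\|^p=|y|^p+K^p\operatorname{row}(y)^p+K^p\operatorname{col}(y)^p+K^{4p}\operatorname{cell}(y)^p+K^{5p}\rho(y)^p. \tag{5}$$
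Then
$$|y|\le\|y\|\le4K^4|y|+K^5\rho(y)\lesssim K^5|y|. \tag{6}$$

**Proposition 3.** *There are a standard probability space $\Omega$ and a linear isometry $J:\mathcal H\to L_2(\Omega;\mathcal H)$, not depending on $p$, such that*
$$\|Jy\|_p\lesssim\|y\|,\qquad \|J^*F\|\lesssim\|F\|_p .$$

*Proof.* Take $M^{-1}$-sparse variables $\alpha_k,\beta_l$, $M^{-2}$-sparse variables $\gamma_{kl}$, and copies $W_{kl}$ of $W$, all independent. Define
$$(Jy)(k,l)=(\alpha_k\beta_l\gamma_{kl})^{1/2}\,W_{kl}^{1/2}y(k,l).$$
This is an isometry by Proposition 2(i).

Put $a_{kl}=|y(k,l)|^2$. Apply (1) conditionally on $\alpha,\beta$, and use Proposition 2(iii), $\mathbb E\alpha_k^r=\mathbb E\beta_l^r=K^p$ and $\mathbb E\gamma_{kl}^r=K^{2p}$. This gives
$$\|Jy\|_p^p\lesssim\mathbb E\Big(\sum_{k,l}\alpha_k\beta_la_{kl}\Big)^r+K^{4p}\operatorname{cell}(y)^p+K^{5p}\rho(y)^p.$$
Applying (1) first in $\alpha$ and then in $\beta$, we get
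$$\begin{aligned}
\mathbb E\Big(\sum_{k,l}\alpha_k\beta_la_{kl}\Big)^r
&\lesssim\mathbb E\Big(\sum_l\beta_l\sum_ka_{kl}\Big)^r+K^p\sum_k\mathbb E\Big(\sum_l\beta_la_{kl}\Big)^r\\
&\lesssim|y|^p+K^p\operatorname{col}(y)^p+K^p\operatorname{row}(y)^p+K^{2p}\operatorname{cell}(y)^p.
\end{aligned}$$
This proves the first estimate.

For the second, let $(\Pi_\tau)$ be orthogonal projections on $\mathcal H$ with $\sum_\tau|\Pi_\tau y|^2\le2|y|^2$. Suppose that $\mathbb P(Jy\ne0)\le M^{-e}$ whenever $y$ lies in the range of some $\Pi_\tau$. For such $y$, Cauchy–Schwarz gives $\|Jy\|_1\le M^{-e/2}|y|$. So the map $F\mapsto(\Pi_\tau J^*F)_\tau$ has norm at most $M^{-e/2}$ from $L_\infty(\mathcal H)$ to $\ell_\infty(\mathcal H)$. It has norm at most $\sqrt2$ from $L_2(\mathcal H)$ to $\ell_2(\mathcal H)$. By Riesz–Thorin interpolation,
$$\Big(\sum_\tau|\Pi_\tau J^*F|^p\Big)^{1/p}\le2K^{-e}\|F\|_p. \tag{7}$$

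Let $y=J^*F$. Clearly $|y|\le\|F\|_p$. Apply (7) to the rows and to the columns with $e=1$, and to the cells with $e=4$. This bounds the next three terms of (5).

For the last term, let $S\subset\mathcal V$ index the $\kappa$ largest coefficients of $y$ in each cell. By Lemma 1(a) and Proposition 2(ii), inequality (7) applies with $e=5$ to the lines spanned by the members of $S$. Using Lemma 1(b) in each cell for the other coefficients, we obtain
$$K^5\rho(y)\le2\|F\|_p+K\eta\cdot K^4\operatorname{cell}(y)\lesssim\|F\|_p.\qquad∎$$

Now take $M_n=2^{5^n}$ for $n\ge1$, and attach the subscript $n$ to the corresponding objects. Thus
$$K_{n+1}=K_n^5 .$$
Put
$$Y_n=Y(M_n),\qquad Y=\Big(\bigoplus_{n\ge1}Y_n\Big)_p,\qquad Y_\Lambda=\Big(\bigoplus_{n\in\Lambda}Y_n\Big)_p\subset Y.$$

To pass to scalar functions, regard $\mathcal H_n$ as a Hilbert space over the desired field. Map an orthonormal basis to independent standard Gaussians over that field. The resulting isometry into $L_2$ is bounded into $L_p$ with a constant depending only on $p$, and its adjoint is contractive on $L_p$. Composing pointwise with $J_n$ gives an isometry $\widetilde J_n$ of $\mathcal H_n$ into a scalar $L_2$-space that satisfies both estimates of Proposition 3.

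Identify the underlying atomless probability space with $(2^{-n},2^{-n+1}]$, carrying normalized Lebesgue measure. Then $\widetilde J_n\widetilde J_n^*$ is an orthogonal projection, bounded on $L_p$ uniformly in $n$. Since $\widetilde J_n^*\widetilde J_n=I$, its range is isomorphic to $Y_n$, uniformly in $n$. Define
$$P_\Lambda=\bigoplus_{n\in\Lambda}\widetilde J_n\widetilde J_n^*,$$
acting as zero on the other intervals. This projection is bounded on $L_p$, and by self-adjointness on $L_{p'}$, where $1/p+1/p'=1$. Moreover,
$$P_\Lambda(L_p)\simeq Y_\Lambda,\qquad P_\Lambda(L_{p'})\simeq Y_\Lambda^*. \tag{8}$$

## 4. The other summands do not interfere

From now on, operators need only be real-linear. Write $y_m$ for the component of $y\in Y$ in the block $Y_m$. A family $\mathcal T$ of operators on $Y$ is *$R$-bounded with constant $L$* if
$$\mathbb E\Big\|\sum_a\varepsilon_aT_az_a\Big\|^p\le L^p\,\mathbb E\Big\|\sum_a\varepsilon_az_a\Big\|^p$$
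for all finite families $T_a\in\mathcal T$, $z_a\in Y$. Finite families of bounded operators are $R$-bounded.

Fix a free ultrafilter $\mathcal U$ on $\mathbb N$. Limits in $i$ and $j$ are taken along $\mathcal U$, and $\operatorname{Lim}=\lim_i\lim_j$.

**Proposition 4.** *Let $\mathcal T$ be $R$-bounded with constant $L$, let $S_{ij},T_{ij}\in\mathcal T$ for $i,j\in\mathbb N$, and fix $n$. For $x\in H_n$, regard $x^{ij}$ as an element of $Y_n\subset Y$. The following hold with constants depending only on $p$ and $L$.*

(a) *$\operatorname{Lim}|(S_{ij}x^{ij})_n|\lesssim|x|$ for every $x\in H_n$.*

(b) *If $v\in V_n$ and $T_{ij}S_{ij}v^{ij}=v^{ij}$ for all $i,j$, then*
$$1\lesssim K_n^{-1}+\operatorname{Lim}\rho\big((S_{ij}v^{ij})_n\big).$$

*Proof.* Write $K=K_n$. Define the *profile* $\sigma(y)$ of $y\in Y$ to be the nonnegative family with the following coordinates.

| Coordinate | Value |
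|---|---|
| block $m$ | $\lvert y_m\rvert^2$ |
| row $(m,k)$ | $K_m^2\lvert y_m(k,\cdot)\rvert^2$ |
| column $(m,l)$ | $K_m^2\lvert y_m(\cdot,l)\rvert^2$ |
| cell $(m,k,l)$ | $K_m^8\lvert y_m(k,l)\rvert^2$ |
| frame $(m,k,l,w)$, $w\in V_m$ | $K_m^{10}\lvert\langle y_m(k,l),w\rangle\rvert^2$ |

Then $\|y\|^2=\|\sigma(y)\|_r$. A *restriction* of $y$ is obtained by replacing the entries in some cells by zero. Restriction decreases the profile coordinatewise.

The Khintchine–Kahane inequality in each coordinate shows that $\mathbb E\|\sum\varepsilon_az_a\|^p$ is comparable to $\|\sum\sigma(z_a)\|_r^r$. Hence, for $T_a\in\mathcal T$ and $\lambda_a\ge0$,
$$\Big\|\sum_a\lambda_a\sigma(T_az_a)\Big\|_r\lesssim\Big\|\sum_a\lambda_a\sigma(z_a)\Big\|_r. \tag{9}$$

For a bounded array $\mathbf z=(z_{ij})$ in $Y$, put
$$\sigma_i(\mathbf z)=\lim_j\sigma(z_{ij}),\qquad \sigma_\infty(\mathbf z)=\lim_i\sigma_i(\mathbf z).$$
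These are coordinatewise limits, equivalently weak limits in $\ell_r$.

**Step 1: upper bounds.** Let $|x|=1$ and $y_{ij}=S_{ij}x^{ij}$. We claim that
$$\|y_{ij}\|\lesssim K^5,\qquad\|\sigma_i(\mathbf y)\|_r\lesssim K^2,\qquad\|\sigma_\infty(\mathbf y)\|_r\lesssim1. \tag{10}$$
The first bound follows from (6). If $A,B\subset\mathbb N$ have $s$ and $t$ elements, then (9) and a direct computation of the profiles of the $x^{ij}$ give
$$\Big\|\frac1{st}\sum_{i\in A,\,j\in B}\sigma(y_{ij})\Big\|_r\lesssim1+K^2s^{-2\theta}+K^2t^{-2\theta}+K^{10}(st)^{-2\theta}.$$
On any finite set of coordinates, $\sigma_i(\mathbf y)$ can be approximated by such averages with $A=\{i\}$ and $t$ arbitrarily large. Likewise $\sigma_\infty(\mathbf y)$ can be approximated with both $s$ and $t$ arbitrarily large, by choosing first $A$ and then $B$. This proves (10).

The block coordinates of $\sigma_\infty(\mathbf y)$ now give
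$$\sum_m\operatorname{Lim}|(y_{ij})_m|^p\lesssim1, \tag{11}$$
which proves (a). For the rest of the proof, $x=v$ is as in (b).

**Step 2: four tests.** Define
$$f_{ij}(z)=\langle(T_{ij}z)_n(i,j),v\rangle,\qquad\Phi(\mathbf z)=\operatorname{Lim}|f_{ij}(z_{ij})|.$$
Then $\Phi$ is a seminorm on bounded arrays, and $\Phi(\mathbf y)=1$.

Call a sequence $(\mathcal A_i)$ of sets of profile coordinates *separated* if every member of $\mathcal U$ contains infinitely many indices $i$ whose sets $\mathcal A_i$ are pairwise disjoint. We claim:

- **(T1)** $\Phi(\mathbf z)\lesssim K^{-5}\operatorname{Lim}\|z_{ij}\|$.
- **(T2)** $\Phi(\mathbf z)^2\lesssim K^{-2}\lim_i\|\sigma_i(\mathbf z)\|_r$.
- **(T3)** $\Phi(\mathbf z)^2\lesssim\|\sigma_\infty(\mathbf z)\|_r$.
- **(T4)** $\Phi(\mathbf z)^2\lesssim K^{-2}\operatorname{Lim}\|\sigma(z_{ij})1_{\mathcal A_i^c}\|_r$ whenever $(\mathcal A_i)$ is separated.

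Test (T1) follows from $K^5|f_{ij}(z)|\le\|T_{ij}z\|$.

The block coordinate $n$ of $\sigma(T_{ij}z)$ is at least $|f_{ij}(z)|^2$. Its row coordinate $(n,i)$ and column coordinate $(n,j)$ are at least $K^2|f_{ij}(z)|^2$. Thus, for finitely supported probability weights $\lambda_{ij}$, (9) gives
$$\sum\lambda_{ij}|f_{ij}(z_{ij})|^2\lesssim\Big\|\sum\lambda_{ij}\sigma(z_{ij})\Big\|_r. \tag{12}$$
If the weights involve only one $i$, or only one $j$, the right side may be multiplied by $K^{-2}$.

Let $0<\varphi<\Phi(\mathbf z)$. There is $A\in\mathcal U$ such that $B_i=\{j:|f_{ij}(z_{ij})|>\varphi\}$ belongs to $\mathcal U$ for each $i\in A$. By Mazur's theorem, for $i\in A$ the vector $\sigma_i(\mathbf z)$ lies in the norm-closed convex hull of $\{\sigma(z_{ij}):j\in B_i\}$. Likewise $\sigma_\infty(\mathbf z)$ lies in that of $\{\sigma(z_{ij}):i\in A,\ j\in B_i\}$. So (12) gives (T2) and (T3).

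For (T4), let $b$ exceed the iterated limit in its statement. Choose $s$ indices $i\in A$ with pairwise disjoint $\mathcal A_i$ and with $\lim_j\|\sigma(z_{ij})1_{\mathcal A_i^c}\|_r<b$. Then choose one $j$ that lies in all their sets $B_i$ and for which all these norms are less than $b$. Equal weights in (12) give
$$K^2\varphi^2\lesssim b+s^{1/r-1}\sup\|z_{ij}\|^2.$$
Letting $s\to\infty$ proves (T4).

**Step 3: earlier blocks, block $n$, and distant blocks.** By (6), (11) and $K_{n-1}^5=K$, the restriction of $y_{ij}$ to the blocks $m<n$ has iterated limit of norms $\lesssim K$. By (T1), this restriction has $\Phi\lesssim K^{-4}$.

By (6), (11) and (T1), the restriction to block $n$ has
$$\Phi\lesssim K^{-1}+\operatorname{Lim}\rho((y_{ij})_n).$$

Since $\sigma_\infty(\mathbf y)\in\ell_r$, test (T3) provides $m_0>n$ such that the restriction to the blocks $m>m_0$ has $\Phi\le K^{-1}$.

Let $\mathbf y'$ be the restriction to the blocks $n<m\le m_0$. It remains to prove $\Phi(\mathbf y')\lesssim K^{-1}$. From here on we consider only these blocks.

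**Step 4: splitting the later blocks.** Let $u\in Y_m$. Call a row or column *heavy* if its squared Hilbert norm exceeds $|u|^2/M_m$, and *light* otherwise. There are at most $M_m$ heavy rows and at most $M_m$ heavy columns.

Let $u^1$ be the restriction of $u$ to the light rows. Let $u^C$ be its restriction to the cells in a heavy row and a light column. Let $u^2$ be the remainder. Then
$$K_m\operatorname{row}(u^1)\le|u|,\qquad K_m\operatorname{col}(u^C)\le|u|.$$
Since $u^2$ occupies at most $M_m^2$ cells, Hölder's inequality gives $|u^2|\le K_m^2\operatorname{cell}(u)\le K_m^{-2}\|u\|$. Therefore $u^R=u^1+u^2$ satisfies
$$K_m\operatorname{row}(u^R)\le|u|+K_m^{-1}\|u\|.$$

Apply this in each block of each $y'_{ij}$, and sum $p$th powers over $m$. Since $K_m\ge K^5$, (10) and (11) give a splitting $\mathbf y'=\mathbf y^R+\mathbf y^C$ into restrictions with
$$\operatorname{Lim}\|\sigma(y^R_{ij})1_{\text{blocks, rows}}\|_r\lesssim1,\qquad
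\operatorname{Lim}\|\sigma(y^C_{ij})1_{\text{blocks, columns}}\|_r\lesssim1. \tag{13}$$

**Step 5: a gliding hump.** Give each block coordinate level $0$, the row $(m,k)$ level $k$, and the column $(m,l)$ level $l$. Give the cell and frame coordinates at $(m,k,l)$ level $\max(k,l)$. Each level contains finitely many coordinates.

Let $c_i$ be the largest $c\in\{0,\dots,i\}$ such that
$$\|\sigma_i(\mathbf y')1_{\text{level}\le c}\|_r\le\|\sigma_\infty(\mathbf y')\|_r+1,$$
with $c_i=0$ if there is none. For each fixed $c$, this inequality holds for $\mathcal U$-almost all $i$. Hence $\lim_ic_i=\infty$. Choose $d_i>c_i$ with $\|\sigma_i(\mathbf y')1_{\text{level}>d_i}\|_r\le1$, and put $I_i=(c_i,d_i]$. By (10),
$$\lim_i\|\sigma_i(\mathbf y')1_{\text{level}\notin I_i}\|_r\lesssim1. \tag{14}$$

Split the cells $(m,k,l)$ of $y'_{ij}$ into four regions.

*Region 1: $k,l\le d_i$.* For fixed $i$, the profiles of this restriction $\mathbf z$ are supported on a fixed finite set. Thus $\lim_j\|z_{ij}\|^2\le\|\sigma_i(\mathbf y)\|_r\lesssim K^2$. Test (T1) gives $\Phi(\mathbf z)\lesssim K^{-4}$.

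*Region 2: $\max(k,l)>d_i$ and $k,l\notin I_i$.* The profiles of this restriction vanish at all levels in $I_i$. By (14) and (T2), $\Phi\lesssim K^{-1}$.

*Region 3: $k\in I_i$ and $l>d_i$.* First restrict $\mathbf y^R$ to this region. Its block and row coordinates are controlled by (13) and weak lower semicontinuity of the norm. All its other nonzero coordinates have level greater than $d_i$, so their limits in $j$ are controlled by (14). Test (T2) gives $\Phi\lesssim K^{-1}$.

Next restrict $\mathbf y^C$ to this region. Its block and column coordinates are controlled by (13). All its other nonzero coordinates lie in the set $\mathcal A_i$ of row, cell and frame coordinates with $k\in I_i$. These sets are separated because $\lim_ic_i=\infty$. Test (T4) gives $\Phi\lesssim K^{-1}$.

*Region 4: $l\in I_i$ and $k>d_i$.* Argue as in Region 3, applying (T2) to $\mathbf y^C$ and (T4) to $\mathbf y^R$. Now $\mathcal A_i$ consists of the column, cell and frame coordinates with $l\in I_i$.

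Hence $\Phi(\mathbf y')\lesssim K^{-1}$. Together with Step 3 and $\Phi(\mathbf y)=1$, this proves (b). ∎

## 5. Proof of Theorem A

The next lemma concerns a single value of $M$.

**Lemma 5.** *Fix $p>2$ and $b\ge1$. If $M$ is sufficiently large, there are no finite families of vectors $h_a\in H$ and unit vectors $w_a\in\mathcal H$ for which the operators*
$$T_\varepsilon x=\sum_a\varepsilon_ag_a(x)w_a,\qquad g_a(x)=\operatorname{Re}\langle x,h_a\rangle,$$
*satisfy both of the following conditions.*

(A) *$\sum_a|h_a|^2\le bN$, and $|T_\varepsilon x|\le bK|x|$ for all $\varepsilon$ and $x$.*

(B) *At least half of the vectors $v\in V$ satisfy*
$$\mathbb E|T_\varepsilon v|^2\le b,\qquad\max_\varepsilon\rho(T_\varepsilon v)\le b,\qquad\mathbb E\rho(T_\varepsilon v)^p\ge1/b.$$

*Proof.* Suppose such families exist. Constants here depend only on $p$ and $b$. Fix $v$ as in (B), and put $g=\max_a|g_a(v)|$. For $u\in\mathcal V$, let
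$$s_u=\mathbb E|\langle T_\varepsilon v,u\rangle|^2=\sum_ag_a(v)^2|\langle w_a,u\rangle|^2.$$
Every choice of signs satisfies $|\langle T_\varepsilon v,u\rangle|\le b$. Taking real and imaginary parts gives $\sum_a|g_a(v)\langle w_a,u\rangle|\le2b$, so $s_u\le2bg$.

We have $\sum_us_u\le Mb$. By Lemma 1(a), the $\kappa$ largest $s_u$ add up to at most $2b$. Khintchine's inequality and Lemma 1(b) therefore give
$$1\lesssim\mathbb E\rho(T_\varepsilon v)^p\lesssim\sum_us_u^r\lesssim g^{r-1}+\eta^p.$$
For large $M$, it follows that $g\ge c$ for some $c=c(p,b)>0$. Thus the sets
$$V(a)=\{v\in V:|\langle v,h_a\rangle|\ge c\}$$
cover at least half of $V$.

By (A), $\sum_ag_a(x)^2=\mathbb E|T_\varepsilon x|^2\le b^2K^2|x|^2$, so $|h_a|\le bK$. If $V(a)$ had at least $\kappa$ elements, Lemma 1(a) would give $\kappa c^2\le2b^2K^2$, which is false for large $M$. So Lemma 1(a) applies to all of $V(a)$ and yields $|V(a)|\le2|h_a|^2/c^2$. Consequently
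$$MN/2\le\sum_a|V(a)|\le2bN/c^2,$$
which is impossible for large $M$. ∎

To check (A), we will use the following identity, valid for any real orthonormal basis $x_1,\dots,x_{2N}$ of $H$:
$$\sum_a|h_a|^2=\mathbb E\sum_{t=1}^{2N}|T_\varepsilon x_t|^2. \tag{15}$$

**Proof of Theorem A(1).** A complex Banach lattice is real-isomorphic to a real Banach lattice, and duals of Banach lattices are Banach lattices. By (8) and reflexivity, it suffices to show that $Y_\Lambda$ is not real-isomorphic to a real Banach lattice when $p>2$.

Suppose it is, and transfer the lattice structure to $Y_\Lambda$. This lattice is reflexive, hence Dedekind complete. It has finite cotype because it embeds in $L_p$. In a lattice of finite cotype, $(\mathbb E\|\sum\varepsilon_az_a\|^p)^{1/p}$ is uniformly comparable to the norm of the lattice square function of $(z_a)$. This is Maurey's inequality [LT, Theorem 1.d.6 and Section 1.f].

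Let $\mathcal D$ be the family of operators $2Q-I$, where $Q$ is a band projection. They preserve lattice moduli, hence square functions, so $\mathcal D$ is $R$-bounded. Each $D\in\mathcal D$ satisfies $D^2=I$ on $Y_\Lambda$. Extend these operators by zero on the other blocks of $Y$. Constants below may depend on $p$ and on the lattice structure, but not on $n$.

Take $n\in\Lambda$ large. Apply Proposition 4 with $S_{ij}=T_{ij}\in\mathcal D$ chosen to nearly attain the supremum or infimum below. For each $x\in H_n$ and $v\in V_n$, we get
$$\operatorname{Lim}\Big[\sup_{D\in\mathcal D}|(Dx^{ij})_n|\Big]\lesssim|x|,\qquad
\operatorname{Lim}\Big[\inf_{D\in\mathcal D}\rho((Dv^{ij})_n)\Big]\gtrsim1.$$
Use these bounds for the finite set $V_n$ and for a finite $\frac12$-net of the unit sphere of $H_n$. We obtain a single pair $(i,j)$ such that
$$|(Dx^{ij})_n|\lesssim|x|,\qquad\rho((Dv^{ij})_n)\gtrsim1\qquad(D\in\mathcal D,\ x\in H_n,\ v\in V_n). \tag{16}$$

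Let $e$ be the sum of the lattice moduli of a real basis of $\{x^{ij}:x\in H_n\}$. By Freudenthal's spectral theorem [AB], each of these basis vectors is an $e$-uniform limit of linear combinations of disjoint components of $e$. Take a common refinement. For any $\delta>0$, this gives finitely many disjoint positive vectors $e_a$ and real-linear functionals $g_a$ on $H_n$ with
$$\Big\|x^{ij}-\sum_ag_a(x)e_a\Big\|\le\delta|x|\qquad(x\in H_n).$$

For each choice of signs there is $D\in\mathcal D$ with $De_a=\varepsilon_ae_a$ for all $a$. If $\delta$ is small enough, (16) shows that the operators $T_\varepsilon x=\sum_a\varepsilon_ag_a(x)(e_a)_n$ satisfy
$$|T_\varepsilon x|\lesssim|x|,\qquad\rho(T_\varepsilon v)\gtrsim1$$
for all signs, all $x\in H_n$ and all $v\in V_n$.

Discard the zero vectors $(e_a)_n$, normalize the others in $\mathcal H_n$, and rescale the $g_a$. By (15) and Lemma 1(c), conditions (A) and (B) hold with $b$ independent of $n$. Since $\Lambda$ is infinite, this contradicts Lemma 5. ∎

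**Proof of Theorem A(2).** By duality, assume $p>2$. Suppose $Y_\Lambda$ is isomorphic to a complemented subspace of $Y_{\Lambda'}$. Then there are operators $S,T$ on $Y$ with $S(Y)\subset Y_{\Lambda'}$ and $TS=I$ on $Y_\Lambda$. For $n\in\Lambda\setminus\Lambda'$ and $v\in V_n$, we have $(Sv^{ij})_n=0$. Proposition 4(b), applied to $\mathcal T=\{S,T\}$, gives $K_n\lesssim1$. Hence $\Lambda\setminus\Lambda'$ is finite.

Conversely, each $Y_n$ is isomorphic to $\ell_2$ by (6). So if $\Lambda\setminus\Lambda'$ is finite, then $Y_\Lambda\simeq Y_{\Lambda\cap\Lambda'}$, which is complemented in $Y_{\Lambda'}$. ∎

## 6. Finite-dimensional consequences

Let $E_{p,M}$ be $H$ with the norm $(|x|^p+K^p\rho(x)^p)^{1/p}$. It is $2$-isomorphic to a single cell of $Y(M)$, and a cell is $1$-complemented in $Y(M)$. By Section 3, $E_{p,M}$ is therefore $C$-isomorphic to a $C$-complemented subspace of $L_p$, with $C$ independent of $M$. Theorem B follows from the next proposition, with $F=0$, and duality.

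**Proposition 6.** *Fix $p>2$ and $L,b\ge1$, and let $M$ be sufficiently large. Let $F$ be a finite-dimensional real normed space such that*
$$\sum_{t=1}^N\|z_t\|^2\le b\,\mathbb E\Big\|\sum_{t=1}^N\varepsilon_tz_t\Big\|^2\qquad(z_1,\dots,z_N\in F). \tag{17}$$
*Then the real space $E_{p,M}\oplus_2F$ has no $L$-unconditional basis.*

*Proof.* Constants here depend only on $p,L,b$. Suppose there is such a basis, with sign-change operators $D_\varepsilon$. For $x\in E_{p,M}$, write $D_\varepsilon x=(T_\varepsilon x,R_\varepsilon x)$. Then $T_\varepsilon$ has the form considered in Lemma 5, and $|T_\varepsilon x|\lesssim\|x\|\lesssim K|x|$.

For any complex orthonormal basis $\mathcal B$ of $H$, Khintchine's inequality gives
$$\mathbb E\Big\|\sum_{x\in\mathcal B}\varepsilon'_xx\Big\|^2\lesssim N+K^2(MN)^{2/p}\lesssim N.$$
By (17), for each fixed $\varepsilon$,
$$\sum_{x\in\mathcal B}\big(|T_\varepsilon x|^2+\|R_\varepsilon x\|^2\big)\lesssim N.$$
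Applying this to $\mathcal B$ and $\sqrt{-1}\,\mathcal B$ and using (15) gives (A).

Now apply it to the $M$ bases that make up $V$, and average over $\varepsilon$. At least half of the vectors $v\in V$ satisfy $\mathbb E(|T_\varepsilon v|^2+\|R_\varepsilon v\|^2)\lesssim1$. Since $K\le\|v\|\lesssim K$, these vectors also satisfy
$$\max_\varepsilon\rho(T_\varepsilon v)\lesssim1,\qquad K^2\lesssim\mathbb E\|D_\varepsilon v\|^2\lesssim1+K^2\,\mathbb E\rho(T_\varepsilon v)^2.$$
For large $M$ this gives (B), contradicting Lemma 5. ∎

**Corollary 7.** *Some complemented subspace of a separable reflexive real Banach lattice fails DPR local unconditional structure.*

*Proof.* For $2<p\le4$, the constants in (1) and in the Gaussian moment bounds are uniformly bounded. The error terms in Sections 2 and 3 tend to zero as $M\to\infty$ for each fixed $p$. So the constant $C$ above is absolute once $M\ge M(p)$.

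Choose $p_n\in(2,4]$ and then $E_n=E_{p_n,m_n}$ inductively, writing $N_n$ for the complex dimension of $E_n$.

- Take $p_n$ so close to $2$ that $N_k^{1/2-1/p_n}\le2$ for all $k<n$. By cotype $p_n$ and Hölder's inequality, $E_n$ will then satisfy (17) for $N_k$ vectors, $k<n$, with an absolute constant $b_0$.
- Take $b_n\ge b_0$ larger than the squared Euclidean distances of $E_1,\dots,E_{n-1}$. Choose $m_n\ge M(p_n)$ large enough for Proposition 6 with $L=n$ and $b=b_n$.

The space $Z=(\bigoplus E_n)_2$ is isomorphic to a complemented subspace of $(\bigoplus L_{p_n})_2$. Inequality (17) passes to $\ell_2$-sums and to subspaces. Hence every finite-dimensional subspace of $Z$ containing $E_n$ has the form $E_n\oplus_2F$, where $F$ satisfies (17) with constant $b_n$. No such subspace has an $n$-unconditional basis. ∎

The method requires $1<p<\infty$. It does not address the complemented subspace problems for $L_1$ and $C[0,1]$.
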